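\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\wi}{\widetilde{\iota}}
\newcommand{\wrho}{\widetilde{\rho}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Div}{\operatorname{div}}
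\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}

\begin{document}

\title{Retracts of Toric Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a local ring with a toric singularity and $A$ a retract of $R$.
We prove that the singularity of $A$ is toric. The retraction is not required to respect any grading, torus action or boundary.

First we show that if $R$ is log regular in the sense of Kato, of equal or mixed characteristic, then so is $A$.

Next we take $R=k[[M]]$, where $k$ is any field and $M$ is an affine monoid, possibly not saturated. We show that a monomial map carries $A$ isomorphically onto a ring $k[[N]]$. For saturated $M$, this classifies the retracts of $R$ up to isomorphism, and there are only finitely many. As a global application, every two-dimensional retract of a normal complex affine toric variety is toric.
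\end{abstract}

\maketitle

\section{Introduction}

All rings are commutative and non-zero. A ring $A$ is a {\it retract} of a ring $R$ if there are homomorphisms
$$A\xrightarrow{\ \iota\ } R\xrightarrow{\ \rho\ } A \qquad\text{with}\qquad \rho\circ\iota=\mathrm{id}_A .$$
For algebras over a given field $k$, both maps are taken to be $k$-linear. Dually, a scheme $Y$ is a {\it retract} of a scheme $X$ if some morphism $r:X\to Y$ has a section.

By an {\it affine monoid} we mean a finitely generated submonoid $M$ of a lattice, whose only invertible element is $0$. We write $M^{\gp}$ for the group it generates. The monoid $M$ is {\it saturated} if it contains every element of $M^{\gp}$ having a positive multiple in $M$. A submonoid $F\subseteq M$ is a {\it face} if $m,m'\in M$ and $m+m'\in F$ imply $m,m'\in F$. The ring $k[[M]]$ of formal sums $\sum_{m\in M}a_m\chi^m$ is the complete local ring of the toric variety $\Spec k[M]$ at its fixed point.

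A noetherian local ring $(R,\fm_R)$ is {\it log regular} if there are a saturated affine monoid $M$ and a homomorphism $\alpha:M\to (R,\cdot)$ with the following property: the ideal $I$ generated by $\alpha(M\setminus\{0\})$ lies in $\fm_R$, the ring $R/I$ is regular, and
$$\dim R=\dim R/I+\rank M^{\gp}.$$
This is Kato's notion of a toric singularity, which needs no ground field; see \cite{Ka94}. The local rings of normal toric varieties and of semistable models over discrete valuation rings are log regular.

Costa \cite{Co} asked whether a retract of a polynomial ring is a polynomial ring, and he settled the local form of this problem: a retract of a regular ring is regular. The aim of this paper is to settle the corresponding local problem for toric varieties. Our first result does so in Kato's generality.

\begin{theorem}\label{thm-logreg}
Every retract of a log regular local ring is log regular.
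\end{theorem}

The retract problem for toric rings was raised, in the graded category, by Bruns and Gubeladze \cite{BG}. They conjectured that a graded retract of a polytopal algebra is polytopal, and proved this in several cases, including retracts of dimension two. Epstein and Nguyen \cite{EN} proved the analogous statement for graded retracts of Stanley--Reisner rings. A graded retraction of such an algebra is a linear projection, whereas the retractions considered here are given by arbitrary functions or power series.

For these general retractions, the restrictions on singularities that we know of come from the fact that a retract is a pure subring. Thus, over $\CC$, a retract of a normal toric variety has rational singularities by Boutot \cite{Bo}, and is of klt type by Zhuang \cite{Zh}. Purity alone does not give a toric structure; see Remark \ref{rmk-sharp}.

Over a field we can say more, and normality is no longer needed. In geometric terms, the next theorem says that if a morphism from a formal toric germ has a section, then it has a section whose image is the closure of an orbit of a subtorus.

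\begin{theorem}\label{thm-section}
Let $k$ be a field, $M$ an affine monoid, and $A$ a retract of $k[[M]]$ with inclusion $\iota:A\to k[[M]]$. Then there exist
\begin{itemize}
\item[(i)] a face $F$ of $M$ and a character $c:F^{\gp}\to k^\times$, and
\item[(ii)] a surjective homomorphism $\pi:F\to N$ of affine monoids with $\pi^{-1}(0)=\{0\}$,
\end{itemize}
for which the following hold.
\begin{itemize}
\item[(1)] Let $q:k[[M]]\to k[[N]]$ send $\chi^m$ to $c(m)\chi^{\pi(m)}$ for $m\in F$, and to $0$ for $m\notin F$. Then $q\circ\iota:A\to k[[N]]$ is an isomorphism.
\item[(2)] If $M$ is saturated, then there is a homomorphism $\tau:N\to F$ with $\pi\circ\tau=\mathrm{id}_N$.
\end{itemize}
\end{theorem}

\begin{remark}
We recognize a toric singularity by the regularity of a multisection ring. This principle goes back to Cox \cite{Cox} and Hu and Keel \cite[Corollary 2.10]{HK}. It also underlies the characterizations by complexity of Brown, McKernan, Svaldi and Zong \cite{BMSZ} and of Moraga and Svaldi \cite{MoS}. The difficulty in our situation is that neither the toric boundary nor the class group of $R$ behaves well under a retraction; see Example \ref{eg}. We therefore replace the Cox ring of $R$ by a regular $R$-algebra $S$ which has one variable for each prime divisor of $\Spec A$ lying in the boundary. Rings of this shape are familiar from the theory of toric stacks (cf.~\cite{GS}). The main step is Lemma \ref{lem-primes}: after a homogeneous localization, each prime divisor of $\Spec A$ pulls back to a single prime element of $S$.
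\end{remark}

Theorem \ref{thm-section} yields a combinatorial classification.

\begin{corollary}\label{cor-class}
Let $k$ be a field and $M$ a saturated affine monoid. Up to isomorphism, the retracts of $k[[M]]$ are exactly the rings $k[[e(F)]]$, where $F$ is a face of $M$ and $e:F\to F$ is an idempotent homomorphism with $e^{-1}(0)=\{0\}$. If $M$ has $h$ irreducible elements, then there are at most $2^h$ isomorphism classes of retracts.
\end{corollary}

A variety over an algebraically closed field $k$ has {\it toric singularities} if the complete local ring at each closed point is isomorphic to $k[[M]]$ for some saturated affine monoid $M$.

\begin{corollary}\label{cor-var}
Let $X$ be a variety with toric singularities over an algebraically closed field. Then every retract of $X$ has toric singularities.
\end{corollary}

In characteristic zero, two-dimensional retracts of polynomial rings are polynomial rings; see Nagamine \cite{Na} and Chakraborty, Dasgupta, Dutta and Gupta \cite{CDDG}. Combining Corollary \ref{cor-var} with a theorem of Koras and Russell \cite{KR}, we extend this over $\CC$ to all normal affine toric varieties.

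\begin{corollary}\label{cor-surface}
Let $X$ be a normal affine toric variety over $\CC$, of any dimension, and $Y$ a retract of $X$ with $\dim Y\le 2$. Then $Y$ is a toric variety.
\end{corollary}

The following examples show why a toric structure on $A$ cannot simply be induced from the one on $R$.

\begin{example}\label{eg}
(1) Let $A=k[[x,y]]\subset R=k[[x,y,z]]$, and let $\rho$ send $z$ to an arbitrary non-zero $f\in\fm_A$. The toric boundary $\{xyz=0\}$ restricts to the curve $\{xyf=0\}$, which can be arbitrarily singular.

(2) Let $R$ be the completed cone over $\mathbb{P}^1\times\mathbb{P}^1$ embedded by $\mathcal{O}(2,1)$. It is topologically generated by the monomials $a_ia_jb_l$ with $i,j,l\in\{1,2\}$. Let $A=k[[a_1^2,a_1a_2,a_2^2]]$, and set
$$\iota(a_ia_j)=a_ia_jb_1,\qquad \rho(a_ia_jb_l)=a_ia_j .$$
The morphism $\Spec R\to\Spec A$ contracts the divisor $\{b_1=0\}$ to the singular point. The group $\Cl(A)\cong\Z/2\Z$ does not embed in $\Cl(R)\cong\Z$.
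\end{example}

\begin{remark}\label{rmk-sharp}
In Theorem \ref{thm-logreg}, one cannot weaken ``retract'' to ``subring which is a direct summand as a module''. The complex $E_8$ surface singularity is such a subring of $\CC[[x,y]]$. It is factorial and singular, so it is not toric.

The conclusion of Corollary \ref{cor-var} cannot be made global, even for $X=\A^4$. In positive characteristic, Gupta \cite{Gu} showed that there is a threefold $Y\not\cong\A^3$ with $Y\times\A^1\cong\A^4$. This $Y$ is not toric, since a smooth affine toric variety with only constant units is an affine space. We make no claim about Costa's global problem beyond Corollary \ref{cor-surface}.
\end{remark}

\section{Preliminary results}

\begin{setup}{\bf Notation and terminology.}\label{nat}
The set $\N$ contains $0$. For $a\in\N^d$, we write $|a|$ for the sum of its coordinates.

Let $K$ be a free abelian group of finite rank. A $K$-graded ring $B$ is {\it graded-local} if its homogeneous non-units generate a proper ideal $\fp$. In this case $\fp$ contains every proper homogeneous ideal, and every non-zero homogeneous element of $B/\fp$ is invertible. So $B/\fp$ is a domain, and every graded $B/\fp$-module has a homogeneous basis. The usual proof of Nakayama's lemma applies: homogeneous elements generate a finitely generated graded $B$-module as soon as they do so modulo $\fp$.
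\end{setup}

The following lemma is essentially contained in \cite{Co}.

\begin{lemma}\label{lem-costa}
Let $A$ be a retract of $R$. If $R$ is noetherian, local, complete noetherian local, a domain, a normal domain, or regular local, then so is $A$. In the local case, $\iota$ and $\rho$ are local and identify the residue fields.
\end{lemma}

\begin{proof}
Since $A$ is both a quotient and a subring of $R$, only normality and regularity need an argument. Suppose $R$ is normal and $a/b$ is integral over $A$, with $a,b\in A$. Then $\iota(a)=\iota(b)f$ for some $f\in R$, so $a/b=\rho(f)\in A$.

Suppose $R$ is regular local. The map $\fm_A/\fm_A^2\to\fm_R/\fm_R^2$ is split injective. Hence the composite
$$\operatorname{Sym}(\fm_A/\fm_A^2)\to\gr_{\fm_A}A\to\gr_{\fm_R}R=\operatorname{Sym}(\fm_R/\fm_R^2)$$
is injective. So the first arrow is bijective, and $A$ is regular.
\end{proof}

We shall use the results of Kato in the following form.

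\begin{theorem}[cf.~\cite{Ka94}]\label{thm-kato}
Let $R$ be a local ring which is log regular with respect to $\alpha:M\to R$.
\begin{itemize}
\item[(1)] The ring $R$ is a normal domain.
\item[(2)] For a face $F$ of $M$, the ring $R/(\alpha(M\setminus F))$ is log regular with respect to the map induced by $\alpha|_F$.
\item[(3)] Let $Q=\N^a\oplus\Z^b$, and let $M\to Q$ be a homomorphism such that $M^{\gp}\to Q^{\gp}$ is injective with torsion-free cokernel. Then $R\otimes_{\Z[M]}\Z[Q]$ is a regular ring.
\end{itemize}
\end{theorem}

\begin{proof}
Parts (1) and (2) are \cite[Theorem 4.1 and Proposition 7.2]{Ka94}. For (3), the log scheme $\Spec R$ is log regular at every point by \cite[Proposition 7.1]{Ka94}. With the log structure defined by $Q$, the spectrum of $R\otimes_{\Z[M]}\Z[Q]$ is log smooth over $\Spec R$ by \cite[Theorem 3.5]{Ka89}. So it is log regular by \cite[Theorem 8.2]{Ka94}. At each of its points, the log structure modulo units is a free monoid $\N^{a'}$. Thus the local ring has a regular quotient of codimension $a'$ cut out by $a'$ elements, and is therefore regular.
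\end{proof}

\begin{lemma}\label{lem-ufd}
Let $(B,\fp)$ be a graded-local ring which is noetherian and regular. Then $B$ is a domain, and every non-zero homogeneous element of $B$ is a homogeneous unit times a product of homogeneous prime elements.
\end{lemma}

\begin{proof}
As the grading group is torsion-free, the primes minimal over a homogeneous ideal are homogeneous. So all minimal primes of $B$ lie in $\fp$. Since $B$ is reduced and $B_\fp$ is a domain, $B$ is a domain.

Let $b$ be a non-zero homogeneous non-unit and $\fq$ a prime minimal over $bB$. Then $\fq$ is homogeneous of height one, and it is an invertible module because $B$ is regular. Hence $\fq/\fp\fq$ is free of rank one over $B/\fp$, and $\fq$ is generated by one homogeneous element by \ref{nat}. So $b$ has a homogeneous prime factor. We conclude by noetherian induction.
\end{proof}

\section{The multisection ring}

\begin{setup}{\bf Some notation.}\label{setup-C}
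Let $(A,\fm_A)$ be a normal noetherian local domain with residue field $\kappa$ and fraction field $L$. Let $\cE$ be a finite set of prime divisors on $\Spec A$. Denote by $K=\Z^{\cE}$ the group of divisors supported on $\cE$, and by $\Lambda\subseteq K$ the subgroup of principal ones. Inside the group ring $L[K]=\bigoplus_{D\in K}L\,t^D$, consider the $K$-graded domain
$$C=\bigoplus_{D\in K}A(D)\,t^D,\qquad A(D)=\{f\in L^\times\mid \Div f+D\ge0\}\cup\{0\}.$$
Its part of degree zero is $A$.

A non-zero homogeneous element $x=ft^D$ of $C$ has the effective {\it zero divisor} $Z(x)=\Div f+D$. We have $Z(xx')=Z(x)+Z(x')$, and $x$ is a unit if and only if $Z(x)=0$. For $E\in\cE$, we have $Z(t^E)=E$.

Since $\Lambda$ is free, we can choose units $\varepsilon^\lambda\in C$ of degree $\lambda\in\Lambda$ with $\varepsilon^{\lambda+\lambda'}=\varepsilon^\lambda\varepsilon^{\lambda'}$. The homogeneous units of $C$ are the elements of $A^\times\varepsilon^\lambda$ for $\lambda\in\Lambda$. So the homogeneous non-units span the ideal
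$$\fn=\bigoplus_{\lambda\in\Lambda}\fm_A\,\varepsilon^\lambda\ \oplus\ \bigoplus_{D\notin\Lambda}A(D)\,t^D .$$
Thus $(C,\fn)$ is graded-local, and $C/\fn=\kappa[\Lambda]$. We put $\fa_j=A\cap\fn^j$.
\end{setup}

The next result is a local version of the fact that a variety with a polynomial Cox ring is toric. Grading by $K$, instead of by the class group, lets us avoid any hypothesis on $\kappa$ or on torsion in $\Cl(A)$.

\begin{proposition}\label{prop-C}
Suppose that $C$ is noetherian and $C_\fn$ is regular. Let $x_1,\dots,x_d\in\fn$ be homogeneous elements whose classes form a basis of $\fn/\fn^2$ over $\kappa[\Lambda]$. Then the following hold.
\begin{itemize}
\item[(1)] The ring $\gr_\fn C$ is the polynomial ring over $\kappa[\Lambda]$ in the classes of $x_1,\dots,x_d$.
\item[(2)] The ideals $\fa_j$ define the $\fm_A$-adic topology on $A$.
\item[(3)] The ring $A$ is log regular.
\end{itemize}
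\end{proposition}

\begin{proof}
The $x_i$ form a regular system of parameters of $C_\fn$. So the surjection $\kappa[\Lambda][X_1,\dots,X_d]\to\gr_\fn C$ becomes bijective over the fraction field of $\kappa[\Lambda]$. Hence it is injective, which proves (1).

The Rees ring $\bigoplus_j\fn^j$ is noetherian. Its part of $K$-degree zero, namely $\bigoplus_j\fa_j$, is a subring and a direct summand, so it is noetherian too. It is therefore generated over $A$ in degrees $1\le j\le j_0$ for some $j_0$. As $\fa_1=\fm_A$, we get
$$\fm_A^j\subseteq\fa_j\subseteq\fm_A^{\lceil j/j_0\rceil},$$
which proves (2).

For $a\in\N^d$, put $D(a)=\sum a_i\deg x_i$. Then $N=\{a\in\N^d\mid D(a)\in\Lambda\}$ is the intersection of $\N^d$ with a subgroup of $\Z^d$, so it is a saturated affine monoid. Define a homomorphism
$$\beta:N\to (A,\cdot),\qquad \beta(a)=x^a\varepsilon^{-D(a)} .$$
Taking degree zero in (1), we see that the $\beta(a)$ with $|a|=j$ give a $\kappa$-basis of $\fa_j/\fa_{j+1}$. Let $I\subseteq\fm_A$ be the ideal generated by $\beta(N\setminus\{0\})$. Then $\fm_A=I+\fa_j$ for all $j\ge1$, so $I=\fm_A$ by (2) and Nakayama's lemma. Moreover, the length of $A/\fa_j$ is the number of $a\in N$ with $|a|<j$, which grows like $j^{\rank N^{\gp}}$. By (2), we get $\dim A=\rank N^{\gp}$. Since $A/I$ is a field, $A$ is log regular with respect to $\beta$.
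\end{proof}

\section{Proof of Theorem \ref{thm-logreg}}\label{sec-logreg}

\begin{setup}{\bf The ring $S$.}\label{setup-S}
Let $R$ be log regular with respect to $\alpha:M\to R$, and let $A$ be a retract of $R$. By Theorem \ref{thm-kato} and Lemma \ref{lem-costa}, $A$ is a normal noetherian local domain. Assume that
\begin{equation}\label{eq-star}
f_m:=\rho(\alpha(m))\ne0\quad\text{for all } m\in M. \tag{$*$}
\end{equation}
Then $m\mapsto f_m$ extends to a homomorphism $M^{\gp}\to L^\times$. Let $\cE$ be the finite set of prime divisors occurring in the divisors $\Div f_m$. We use the notation of \ref{setup-C} for this set, and put
$$\delta:M^{\gp}\to K,\qquad \delta(m)=\Div f_m .$$
For $m\in M\setminus\{0\}$, the divisor $\delta(m)$ is effective and non-zero, since $f_m\in\fm_A$.

Let $Q=\N^{\cE}\oplus M^{\gp}\oplus\Lambda$, and map $M$ to $Q$ by $m\mapsto(\delta(m),m,0)$. The induced map of groups is split injective. So the noetherian ring
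$$P=R\otimes_{\Z[M]}\Z[Q]$$
is regular by Theorem \ref{thm-kato}. Write $y^aw^mu^\lambda$ for the monomial of $(a,m,\lambda)\in Q$, where $y^a=\prod_{E\in\cE}y_E^{a_E}$. Then $P$ is the quotient of $R[Q]$ by the relations
\begin{equation}\label{eq-rel}
\alpha(m)=y^{\delta(m)}w^m\qquad(m\in M).
\end{equation}
We grade $P$ by $K$, with $R$ in degree zero and
$$\deg y_E=E,\qquad \deg w^m=-\delta(m),\qquad \deg u^\lambda=\lambda .$$
The relations \eqref{eq-rel} are homogeneous, and they are respected by the assignments
$$y_E\mapsto t^E,\qquad w^m\mapsto f_m\,t^{-\delta(m)},\qquad u^\lambda\mapsto\varepsilon^\lambda .$$
So these assignments extend $\rho$ to a graded homomorphism $\wrho:P\to C$.

Let $S$ be obtained from $P$ by inverting all homogeneous elements outside $\wrho^{\,-1}(\fn)$. These elements are mapped to units of $C$. Hence we get a graded homomorphism
$$\wrho:S\to C .$$
The ring $S$ is noetherian, regular and graded-local, with maximal homogeneous ideal $\fp=\wrho^{\,-1}(\fn)$. So Lemma \ref{lem-ufd} applies to $S$. We still write $\iota$ for the composite $A\to R\to S$. Then $\wrho\circ\iota$ is the inclusion of $A$ in $C$; in particular, $\iota$ is injective.
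\end{setup}

\begin{lemma}\label{lem-primes}
For each prime divisor $H$ on $\Spec A$, there is a homogeneous prime element $g_H\in S$ such that:
\begin{itemize}
\item[(1)] $\wrho(g_H)\ne0$ and $Z(\wrho(g_H))=H$; and
\item[(2)] for every $f\in L^\times$, the element $\iota(f)$ of the fraction field of $S$ is a unit of $S$ times $\prod_H g_H^{v_H(f)}$, where $v_H$ is the valuation of $H$.
\end{itemize}
\end{lemma}

\begin{proof}
Denote by $\fq_H\subset A$ the prime ideal of $H$. Let $g\in S$ be a homogeneous prime element such that the prime ideal $\fq=\iota^{-1}(gS)$ is non-zero. For non-zero $a\in\fq$, write $\iota(a)=gg'$ with $g'$ homogeneous. Applying $\wrho$ gives $a=\wrho(g)\wrho(g')$. Hence $\wrho(g)\neq0$, and
\begin{equation}\label{eq-div}
\Div a\ \ge\ Z(\wrho(g))\qquad\text{for all non-zero } a\in\fq .
\end{equation}
Since $g$ is not a unit, it lies in $\fp$. So $\wrho(g)\in\fn$, and $Z(\wrho(g))\ne0$. Let $H$ be a component of this divisor. By \eqref{eq-div}, we have $\fq\subseteq\fq_H$, and hence $\fq=\fq_H$. The greatest divisor lying below $\Div a$ for all non-zero $a\in\fq_H$ is $H$ itself. So \eqref{eq-div} gives $Z(\wrho(g))=H$. In this situation, we say that $g$ {\it lies over} $H$.

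Now fix $H$, and choose $a\in A$ with $v_H(a)=1$. By Lemma \ref{lem-ufd}, $\iota(a)$ is a homogeneous unit times a product $g_1\cdots g_l$ of homogeneous primes. By the above, each $g_i$ lies over some $H_i$. Applying $\wrho$, we get
$$\Div a=H_1+\dots+H_l .$$
So exactly one index $i$ has $H_i=H$, and we put $g_H=g_i$. Then (1) holds. Any homogeneous prime lying over $H$ divides $\iota(a)$, and hence is associate to $g_H$. The $g_H$-adic valuation ring dominates the discrete valuation ring $A_{\fq_H}$, and $\iota(a)$ has order one. So the $g_H$-adic valuation restricts to $v_H$ on $L$. This proves (2) for non-zero $f\in A$, and the general case follows.
\end{proof}

\begin{proposition}\label{prop-lift}
In the situation of \ref{setup-S}, the following hold.
\begin{itemize}
\item[(1)] The map $\iota$ extends to a graded homomorphism $\wi:C\to S$ with $\wrho\circ\wi=\mathrm{id}_C$.
\item[(2)] The ring $C$ is noetherian, and $C_\fn$ is regular.
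\item[(3)] The divisors in $\cE$ generate $\Cl(A)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $E\in\cE$. By Lemma \ref{lem-primes}, we have $\wrho(g_E)=a\varepsilon^\lambda t^E$ for some $a\in A^\times$ and $\lambda\in\Lambda$. After dividing $g_E$ by the unit $\iota(a)u^\lambda$, we may assume $\wrho(g_E)=t^E$. Then $\deg g_E=E$.

Define a ring homomorphism from $L[K]$ to the fraction field of $S$ by
$$\wi(ft^D)=\iota(f)\prod_{E\in\cE}g_E^{d_E},\qquad D=\sum d_EE .$$
Let $x=ft^D$ be a non-zero element of $C$, and write $Z(x)=\sum n_HH$ with $n_H\ge0$. By Lemma \ref{lem-primes}, $\wi(x)$ is a unit times $\prod g_H^{n_H}$. So it lies in $S$, and it is homogeneous of degree $D$. The endomorphism $\wrho\circ\wi$ of the domain $C$ fixes $A$ and all the $t^E$. These elements generate the fraction field of $C$, so $\wrho\circ\wi=\mathrm{id}_C$. This proves (1).

By (1), $C$ is a retract of $S$, and $\wi^{\,-1}(\fp)=\fn$. Hence $C_\fn$ is a retract of the regular local ring $S_\fp$, and (2) follows from Lemma \ref{lem-costa}. Finally, every prime divisor $H=Z(\wrho(g_H))$ is linearly equivalent to $\deg g_H\in K$. This proves (3).
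\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-logreg}]
Let $R$ be log regular with respect to $\alpha:M\to R$, and let $A$ be a retract of $R$. Since $A$ is a domain, $F=\{m\in M\mid\rho(\alpha(m))\ne0\}$ is a face of $M$. The map $\rho$ factors through $R/(\alpha(M\setminus F))$, so $A$ is a retract of this ring as well. By Theorem \ref{thm-kato}, we may therefore assume \eqref{eq-star}. Now $A$ is log regular by Propositions \ref{prop-lift} and \ref{prop-C}.
\end{proof}

\section{Proof of Theorem \ref{thm-section}}

We first pick out suitable coordinates among the divisors in $\cE$.

\begin{proposition}\label{prop-choice}
In the situation of \ref{setup-S}, suppose that $R=k[[M]]$ and $\alpha(m)=\chi^m$. Then there are a subset $I\subseteq\cE$ and a character $c:M^{\gp}\to k^\times$ with the following properties.
\begin{itemize}
\item[(1)] The classes of the $t^E$, $E\in I$, form a basis of $\fn/\fn^2$ over $k[\Lambda]$.
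\item[(2)] Let $B=k[[Y_E\mid E\in I]]$. Let $\psi:R\to B$ send $\chi^m$ to $c(m)Y^{\delta(m)}$ if $\delta(m)$ is supported on $I$, and to $0$ otherwise. Then
$$(\psi\circ\iota)^{-1}(\fm_B^j)=\fa_j\qquad\text{for all } j\ge 0.$$
\end{itemize}
\end{proposition}

\begin{proof}
For $m\in M^{\gp}$, the element $\wrho(w^mu^{\delta(m)})$ is a unit of $A$. Let $c(m)\in k^\times$ be its residue, and put
$$z_m=w^mu^{\delta(m)}-c(m).$$
Then $c$ is a character, and $z_m$ has degree zero. The monomials $\chi^m$ with $m\ne0$ generate $\fm_R$. So \eqref{eq-rel} shows that
\begin{equation}\label{eq-max}
\fm_RP\subseteq(y_E\mid E\in\cE).
\end{equation}
Hence the quotient of $P$ by all the $y_E$ and $z_m$ is spanned over $k$ by the $u^\lambda$. It maps to $C/\fn=k[\Lambda]$, taking the $u^\lambda$ to a basis. So this map is an isomorphism, and the $y_E$ and $z_m$ generate the inverse image of $\fn$ in $P$. In particular, they generate $\fp$. Moreover, $\wrho$ and $\wi$ induce mutually inverse isomorphisms between $S/\fp$ and $k[\Lambda]$.

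Using the augmentation $k[\Lambda]\to k$, define the $k$-vector spaces
$$V=(\fp/\fp^2)\otimes_{k[\Lambda]}k,\qquad W=(\fn/\fn^2)\otimes_{k[\Lambda]}k .$$
The maps $\wi$ and $\wrho$ induce maps $W\to V\to W$ whose composite is the identity.

We claim that the image of $W$ in $V$ lies in the span of the $y_E$. Let $x\in\fn$ be homogeneous. If $\deg x=\lambda\in\Lambda$, then $x\in\fm_A\varepsilon^\lambda$. So $\wi(x)$ lies in the ideal generated by the $y_E$, by \eqref{eq-max}. If $\deg x\notin\Lambda$, write $\wi(x)=\sum s_Ey_E+\sum s_mz_m$ with homogeneous coefficients, where $\deg s_m=\deg x$. Since $S/\fp$ vanishes in this degree, we have $s_m\in\fp$ and $s_mz_m\in\fp^2$. The claim follows.

Thus the map $W\to V$ lifts to a linear map $\xi:W\to k^{\cE}$, where $k^{\cE}\to V$ sends the basis vector of $E$ to the class of $y_E$. Let $\eta:k^{\cE}\to W$ send this basis vector to the class of $t^E$. Then $\eta\circ\xi=\mathrm{id}_W$. For $I\subseteq\cE$, denote by $\xi_I:W\to k^I$ the projection of $\xi$, and by $\eta_I:k^I\to W$ the restriction of $\eta$. The Cauchy--Binet formula gives
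$$1=\sum_{|I|=\dim W}\det(\eta_I\circ\xi_I).$$
So there is a subset $I$ for which both $\xi_I$ and $\eta_I$ are bijective. Graded $k[\Lambda]$-modules are free, so the bijectivity of $\eta_I$ implies (1).

The map $\psi$ is well defined, since $\delta(m)\neq0$ for $m\in M\setminus\{0\}$. Extend it to $P$ by
$$\psi(y_E)=Y_E\ \ (E\in I),\qquad \psi(y_E)=0\ \ (E\notin I),$$
$$\psi(w^m)=c(m),\qquad\psi(u^\lambda)=1 .$$
This respects \eqref{eq-rel}, and sends all the $y_E$ and $z_m$ into $\fm_B$. Each element inverted in the definition of $S$ is congruent, modulo the $y_E$ and $z_m$, to an element of some $k^\times u^\lambda$. So it is sent to a unit, and $\psi$ extends to $S$ with $\psi(\fp)\subseteq\fm_B$.

Now $\psi\circ\wi$ induces a homomorphism $\gr_\fn C\to\gr_{\fm_B}B$. By Proposition \ref{prop-C}, it is the composite
$$\gr_\fn C\longrightarrow(\gr_\fn C)\otimes_{k[\Lambda]}k=\operatorname{Sym}W\xrightarrow{\ \operatorname{Sym}\xi_I\ }\gr_{\fm_B}B .$$
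The second arrow is bijective. In the notation of the proof of Proposition \ref{prop-C}, the first arrow sends the class of $\beta(a)$ to the monomial $x^a$. Hence the composite is injective on $\bigoplus_j\fa_j/\fa_{j+1}$. This proves (2).
\end{proof}

For the saturated case, we need one more lemma. Given an affine monoid $F$, let $k[[F]]_\circ$ be the ring obtained from $k[[F]]$ by inverting all monomials. Each of its elements $f$ is a formal sum whose support $\Supp f\subset F^{\gp}$ lies in a translate of $F$. Fix an injective homomorphism $F^{\gp}\to\mathbb{R}$ which is positive on $F\setminus\{0\}$. For $f\ne0$, the set $\Supp f$ has a least element $\ini(f)$ for the resulting order, and $\ini(ff')=\ini(f)+\ini(f')$. Similarly, let $\ell:F^{\gp}\to\Z$ be a linear form which is non-negative on $F$. Then $v_\ell(f)=\min\ell(\Supp f)$ satisfies $v_\ell(ff')=v_\ell(f)+v_\ell(f')$.

\begin{lemma}\label{lem-units}
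Let $F$ be a saturated affine monoid. Then $k[[F]]_\circ$ is factorial, and each of its units $f$ lies in $\chi^{\ini(f)}\,k[[F]]^\times$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop-lift} with $A=R=k[[F]]$. It shows that $\Cl(k[[F]])$ is generated by components of divisors of monomials. So the normal noetherian domain $k[[F]]_\circ$ has trivial class group, and is factorial.

Suppose $ff'=1$, and put $m=\ini(f)$. Then $\ini(f')=-m$. For every $\ell$ as above, we have $v_\ell(f)\le\ell(m)$, $v_\ell(f')\le-\ell(m)$ and $v_\ell(f)+v_\ell(f')=0$. Hence $v_\ell(\chi^{-m}f)=0$. Since $F$ is saturated, it is cut out in $F^{\gp}$ by the inequalities $\ell\ge0$. So $\chi^{-m}f$ lies in $k[[F]]$, and its constant term is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-section}]
Put $R=k[[M]]$. By Lemma \ref{lem-costa}, $A$ is a complete local domain; let $L$ be its fraction field. The set $M'=\{m\in M\mid\rho(\chi^m)\ne0\}$ is a face of $M$, and $\rho$ factors through the quotient $k[[M']]$ of $R$. Faces of $M'$ are faces of $M$. So we may assume that $f_m=\rho(\chi^m)\ne0$ for all $m\in M$.

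Let $\overline M$ be the saturation of $M$ in $M^{\gp}$. The ring $\overline R=k[[\overline M]]$ is log regular, finite over $R$, and contained in $k[[M]]_\circ$. In particular, it is the normalization of $R$. Let $\overline A$ be the normalization of $A$. Then $\iota$ extends to $\overline A\to\overline R$. The map $\rho$ extends to $k[[M]]_\circ\to L$, and the image of $\overline R$ is integral over $A$. The composite $\overline A\to\overline R\to\overline A$ is the identity, since it is so on $A$. Thus $\overline A$ is a retract of $\overline R$ satisfying \eqref{eq-star}, and it is finite over $A$.

We apply Section \ref{sec-logreg} and Proposition \ref{prop-choice} to this retract. We obtain $\delta$, $I$, $c$, the map $\psi:\overline R\to B$, and the ideals $\fa_j\subset\overline A$. Set
$$F=\{m\in M\mid\delta(m)\text{ is supported on } I\},$$
$$\pi=\delta|_F,\qquad N=\pi(F)\subseteq\N^I .$$
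Since $\delta(m)$ is effective and non-zero for $m\in M\setminus\{0\}$, the set $F$ is a face and $\pi^{-1}(0)=\{0\}$. The restriction of $\psi$ to $R$ is the map $q:R\to k[[N]]\subseteq B$ of the statement.

By Proposition \ref{prop-choice}(2), $q\circ\iota$ induces injections
\begin{equation}\label{eq-inj}
A/(A\cap\fa_j)\ \hookrightarrow\ k[[N]]/(k[[N]]\cap\fm_B^j).
\end{equation}
The dimension of the right hand side is the number of $n\in N$ with $|n|<j$. For each $n\in N$, choose $m(n)\in F$ with $\pi(m(n))=n$. The element $f_{m(n)}$ lies in $A$, not merely in $\overline A$. In the ring $C$, it is a homogeneous unit times $\prod_{E\in I}(t^E)^{n_E}$. By Propositions \ref{prop-choice}(1) and \ref{prop-C}(1), the $f_{m(n)}$ with $|n|<j$ are linearly independent over $k$ modulo $\fa_j$. So \eqref{eq-inj} is bijective. By Proposition \ref{prop-C}(2) and the Artin--Rees lemma, the ideals $A\cap\fa_j$ define the $\fm_A$-adic topology on $A$. Passing to the limit in \eqref{eq-inj}, we obtain (1).

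For (2), suppose $M$ is saturated. Then so is $F$. The map $q$ factors through the quotient $k[[F]]$, and we use the same letter for the induced maps $k[[F]]\to k[[N]]$ and $k[[F]]_\circ\to k[[N]]_\circ$. By (1), there is a homomorphism $\sigma:k[[N]]\to k[[F]]$ with $q\circ\sigma=\mathrm{id}$.

We factor the elements $\sigma(\chi^n)$, $n\in N$, in the ring $k[[F]]_\circ$. Since $N$ is finitely generated, only finitely many pairwise non-associate primes $h_1,\dots,h_l$ occur. By Lemma \ref{lem-units}, we can write
\begin{equation}\label{eq-factor}
\sigma(\chi^n)=\theta_n\,\chi^{\mu(n)}\prod_{i=1}^l h_i^{e_i(n)},\qquad \theta_n\in k[[F]]^\times,
\end{equation}
where $\mu:N\to F^{\gp}$ and $e_i:N\to\N$ are additive. Applying $q$ to \eqref{eq-factor} shows that $q(h_i)\ne0$ for each $i$. The support of $q(h_i)$ is contained in $\pi(\Supp h_i)$, where $\pi$ is extended to $F^{\gp}$. So we may choose $m_i\in\Supp h_i$ with $\pi(m_i)=\ini(q(h_i))$. Define the additive map
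$$\tau:N\to F^{\gp},\qquad \tau(n)=\mu(n)+\sum_{i=1}^l e_i(n)\,m_i .$$
Applying $q$ to \eqref{eq-factor} and taking least exponents, we get $\pi(\tau(n))=n$. For every linear form $\ell:F^{\gp}\to\Z$ which is non-negative on $F$, we have
$$\ell(\tau(n))\ \ge\ \ell(\mu(n))+\sum_{i=1}^l e_i(n)\,v_\ell(h_i)\ =\ v_\ell(\sigma(\chi^n))\ \ge\ 0 .$$
As $F$ is saturated, $\tau(n)\in F$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-class}]
By Theorem \ref{thm-section}, every retract has the stated form, with $e=\tau\circ\pi$. Conversely, $k[[F]]$ is a retract of $k[[M]]$. The condition $e^{-1}(0)=\{0\}$ ensures that $e$ has finite fibres, so $e$ induces a retraction $k[[F]]\to k[[e(F)]]$.

Let $n$ be an irreducible element of $e(F)$. If $n=m+m'$ with $m,m'\in M\setminus\{0\}$, then $m,m'\in F$ and $n=e(m)+e(m')$ with both terms non-zero. This is impossible. So $e(F)$ is generated by a subset of the $h$ irreducible elements of $M$.
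\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-var}]
Let $r:X\to Y$ have a section $i$. For a closed point $y\in Y$, the ring $\widehat{\mathcal{O}}_{Y,y}$ is a retract of $\widehat{\mathcal{O}}_{X,i(y)}$. Apply Corollary \ref{cor-class}, and note that $e(F)=\{m\in F\mid e(m)=m\}$ is saturated when $F$ is.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-surface}]
Regard $Y$ as a closed subvariety of $X$, with retraction $r:X\to Y$. It is normal by Lemma \ref{lem-costa}. Write $X=X_0\times T_0$, where $T_0$ is a torus and $X_0$ is a normal affine toric variety with a fixed point $o$. The variety $X_0$ is contractible, has only constant units, and is dominated by an affine space.

Replacing $T_0$ by the smallest translate of a subtorus which contains the image of $Y$, we may assume that no non-trivial character of $T_0$ is constant on $Y$. For a character $\chi$ of $T_0$, the unit $r^*(\chi|_Y)$ is a constant times a character, and it agrees with $\chi$ on $Y$. So it equals $\chi$. Hence $r$ is a morphism over $T_0$. It follows that $Y\to T_0$ has the section $r|_{\{o\}\times T_0}$, and that each geometric fibre of $Y\to T_0$ is a retract of a base change of $X_0$. In particular, these fibres are integral, normal and dominated by affine spaces.

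If $\dim T_0=\dim Y$, then the section is an isomorphism and $Y\cong T_0$. If $\dim T_0=\dim Y-1$, then $T_0$ is a point or $\mathbb{G}_m$, and $Y\to T_0$ is flat with all geometric fibres isomorphic to $\A^1$. Such a morphism is an $\A^1$-bundle by \cite{KM}. It is trivial, as $T_0$ is affine with trivial Picard group. So $Y\cong\A^1\times T_0$.

There remains the case $\dim Y=2$ and $X=X_0$. Then $Y$ is contractible and has only constant units. It is dominated by an affine space, so a resolution of $Y$ has log Kodaira dimension $-\infty$. Also $\Pic(Y)$ injects into $\Pic(X)=0$. A smooth factorial affine surface with only constant units and log Kodaira dimension $-\infty$ is isomorphic to $\A^2$, by \cite{Fu} and \cite{MS}. So we may assume that $Y$ is singular. By Corollary \ref{cor-var}, its singularities are cyclic quotient singularities.

We claim that $Y$ has only one singular point. Let $y\in Y$ be singular, and let $T$ be the big torus of $X$. Consider the morphism
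$$T\times Y\to T\times Y,\qquad (t,z)\mapsto(t,r(t\cdot z)).$$
It is a morphism of flat $T$-schemes, and it is the identity on the fibre over $1$. So it is \'etale near $(1,y)$, by the fibrewise criterion. Hence $r(t\cdot y)$ is a singular point of $Y$ for general $t$. There are finitely many singular points, so $r$ is constant on the closure of $T\cdot y$. This closure contains $o$. Thus $y=r(o)$, and the claim follows.

By \cite{KR}, a contractible normal complex affine surface with exactly one singular point, of quotient type, and whose resolution has log Kodaira dimension $-\infty$, is isomorphic to $\A^2/G$ for a finite subgroup $G\subset\mathrm{GL}_2(\CC)$. We may assume that $G$ contains no pseudo-reflections. Then $G$ is the local fundamental group of the singular point, so it is cyclic. Hence $G$ is diagonalizable, and $Y$ is toric.
\end{proof}

\end{document}
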